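\documentclass[11pt,leqno]{article}
\usepackage{amsthm,amsmath,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ub}{\bar u}
\newcommand{\vb}{\bar v}
\newcommand{\In}{\mathrm{In}}
\newcommand{\D}{\mathcal D}

\title{Nonlinear stability of viscous shock waves under fully nonlocalized perturbations of large mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that spectrally stable Lax shock profiles of any amplitude are asymptotically orbitally stable under perturbations that are neither decaying nor periodic. The perturbation must be small and smooth, but its mass on an interval of length $h$ may grow like $h^\beta$ with $0<\beta\le\frac12$. In particular, its primitive may be bounded by an arbitrarily large constant. The solution approaches a translate of the profile at rate $t^{-(1-\beta)/(2-\beta)}$. The translate can drift like $t^\beta$, and we identify it to leading order. The result covers genuinely nonlinear parabolic systems of two equations, larger such systems without resonant triads and, with no spectral assumption, every viscous shock of the isentropic Navier--Stokes equations. The proof adapts the method of Alexopoulos and de Rijk for largely modulated wave trains: it uses only $L^\infty$-based norms, exchanges part of the diffusive decay rate for smallness, and treats the dominant nonlinearity by the Cole--Hopf transform.
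\end{abstract}

\section{Introduction}

We consider systems of viscous conservation laws
\begin{equation}\label{VCL}
u_t+f(u)_x=(B(u)u_x)_x,\qquad x\in\R,\ t\ge0,\ u\in\R^n,
\end{equation}
with smooth $f$ and $B$. A viscous shock wave is a traveling wave joining two different states $u_\pm$. After a change of frame, it is a steady solution $\ub(x)$. The basic example comes from the isentropic Navier--Stokes equations
\begin{equation}\label{NS}
v_t-U_x=0,\qquad U_t+p(v)_x=\mu\,(U_x/v)_x,\qquad \mu>0,\quad p'<0<p'',
\end{equation}
for the specific volume $v>0$ and the velocity $U$.

Our subject is the evolution of initial data $\ub+w_0$ where $w_0$ is small but spread over the whole line, as for a shock running into a field of sound waves. Does the solution converge to a translate of $\ub$? Conservation laws provide no spectral gap, and the usual source of decay, localization of $w_0$, is missing. Moreover, the shock absorbs mass for all time, so its position need not settle.

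For localized perturbations the theory is mature. Weak shocks were treated in~\cite{Go,MN,SX}. Zumbrun and Howard~\cite{ZH} and Mascia and Zumbrun~\cite{MZ3,MZ4} showed that, at any amplitude, spectral stability implies nonlinear stability under perturbations that are small in $L^1$ and in a Sobolev or supremum norm. Kang, Vasseur and Wang~\cite{KVW} replaced $L^1$ by $H^1$ for weak Navier--Stokes shocks. For recent work on decay rates and on large perturbations see~\cite{CW,ZZ}.

Much less is known without localization. For scalar equations, the maximum principle and explicit formulas give results for periodic~\cite{XYY} and random~\cite{WX} perturbations. The closest result for systems is due to Huang and Yuan~\cite{HY}, who treat~\eqref{NS} with data that become periodic as $x\to\pm\infty$. Their ansatz is built from exponentially decaying periodic solutions, so periodicity is essential. We know of no stability theorem for shock profiles of systems that admits perturbations which are neither decaying nor asymptotically periodic.

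This paper provides one. Besides smallness and smoothness of $w_0$, we only restrict the growth of its mass, measured by
\[
[w_0]_\beta:=\sup_{I}\,|I|^{-\beta}\Big|\int_Iw_0\,dx\Big|,
\]
where $I$ ranges over all bounded intervals. Table~\ref{tab} compares the results.

Our starting point is the work of Alexopoulos and de Rijk~\cite{AdR} on reaction-diffusion wave trains, which builds on the $L^\infty$-theory of~\cite{dR}; see~\cite{dRW} for planar reaction-diffusion fronts. They control phase modulations that are large but have a small derivative, by interpolating between an estimate that decays and an estimate that is small. In our problem the primitive of $w_0$ takes the place of the phase. There are now $n$ interacting phases on each side of the shock, and the shock converts them into one another.

\begin{table}[h]
\centering\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|c|}
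\hline
& shock & perturbation & $L^\infty$-decay\\ \hline
\cite{ZH,MZ4} & spectrally stable & small in $L^1$, and in $L^\infty$ or $H^s$ & $t^{-1/2}$\\ \hline
\cite{KVW} & weak, for~\eqref{NS} & small in $H^1$ & $o(1)$\\ \hline
\cite{HY} & large amplitude, for~\eqref{NS} & small, periodic at $\pm\infty$ & $o(1)$\\ \hline
Thm.~\ref{main} & spectrally stable, (H4) & $\|w_0\|_{C^m}+[w_0]_\beta\ll1$ & $t^{-(1-\beta)/(2-\beta)}$\\ \hline
Cor.~\ref{cor} & spectrally stable, (H4) & $\|w_0\|_{C^m}\ll1$, $[w_0]_0\le M$ & $t^{-1/2+\alpha}$\\ \hline
\end{tabular}
\caption{Stability results for shock profiles of systems. The constants $M$ and $\alpha>0$ are arbitrary. The last two rows apply to all viscous shocks of~\eqref{NS}.}\label{tab}
\end{table}

\subsection{Statement of main result}

Put $A_\pm=f'(u_\pm)$ and $B_\pm=B(u_\pm)$. The first three hypotheses are those of the localized theory.
\begin{itemize}
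\item[(H1)] System~\eqref{VCL} has a steady solution $\ub$ with limits $u_-\ne u_+$, and one of the following holds:
\begin{itemize}
\item[(P)] the eigenvalues of $B$ have positive real part on the closure of the range of $\ub$;
\item[(NS)] \eqref{VCL} is system~\eqref{NS} for $u=(v,U)$, in a frame moving with speed $\sigma\neq0$.
\end{itemize}
\item[(H2)] $A_\pm$ has real, simple, nonzero eigenvalues $a_i^\pm$, with right and left eigenvectors $r_i^\pm,l_i^\pm$ normalized by $l_i^\pm r_j^\pm=\delta_{ij}$. We call the mode $(i,\pm)$ \emph{outgoing} if $\pm a_i^\pm>0$ and \emph{incoming} otherwise. Exactly $n-1$ modes are outgoing (the Lax condition).
\item[(H3)] For some $\eta>0$ and all $\xi\in\R$, the eigenvalues of $-\mathrm i\xi A_\pm-\xi^2B_\pm$ have real part at most $-\eta\xi^2/(1+\xi^2)$.
\item[(H4)] At both end states, the numbers $q^i_{jk}=l_i^\pm f''(u_\pm)(r_j^\pm,r_k^\pm)$ satisfy $q^i_{ii}\ne0$ for all $i$, and $q^i_{jk}=0$ whenever $i,j,k$ are pairwise distinct.
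\end{itemize}
The first part of (H4) is genuine nonlinearity. The second part is void for $n\le2$, and it holds for all systems with a full set of Riemann invariants.

The linearization about the shock is
\[
Lw=\big(B(\ub)w_x+(B'(\ub)w)\ub'-f'(\ub)w\big)_x .
\]
We impose the standard spectral conditions, which together are equivalent to the Evans function criterion of~\cite{ZH,MZ3}.
\begin{itemize}
\item[(D1)] $L$ has no $L^2$-eigenvalue $\lambda\neq0$ with $\operatorname{Re}\lambda\ge0$.
\item[(D2)] $\ub$ is a transverse connection of the profile equation.
\item[(D3)] The outgoing vectors $r_j^\pm$ and $u_+-u_-$ form a basis of $\R^n$.
\end{itemize}
Let $\ell$ be the row vector with $\ell(u_+-u_-)=1$ that annihilates the outgoing $r_j^\pm$. Let $I_k^\pm(t)$ be the interval with endpoints $0$ and $-a_k^\pm t$, and set
\[
X_*(t)=-\sum_{(k,\pm)\text{ incoming}}(\ell r_k^\pm)\;l_k^\pm\int_{I_k^\pm(t)}w_0\,dx .
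\]
We write $C^s$ for the H\"older space of bounded functions on $\R$ and fix $m=36+\frac12$.

\begin{theorem}\label{main}
Assume (H1)--(H4) and (D1)--(D3). Fix $\beta\in(0,\frac12]$ and put $\gamma=\frac{1-\beta}{2-\beta}\in[\frac13,\frac12)$. There are $K,\varepsilon_0>0$ with the following property. If $w_0\in C^m$ satisfies
\[
E_0:=\|w_0\|_{C^m}+[w_0]_\beta^{1/\beta}\le\varepsilon_0,
\]
then~\eqref{VCL} has a unique global classical solution $u\in L^\infty([0,\infty),C^m)$ with $u(0)=\ub+w_0$, and there is $X\in C^1([0,\infty))$ such that for all $t\ge0$
\begin{align}
\|u(\cdot+X(t),t)-\ub\|_{C^m}+|\dot X(t)|&\le KE_0\,(1+E_0^2t)^{-\gamma},\label{est1}\\
|X(t)-X_*(t)|&\le K\,(1+E_0^2t)^{\frac{\beta}{2-\beta}}.\label{est2}
\end{align}
\end{theorem}

\begin{corollary}[Large primitives]\label{cor}
Under the same hypotheses, fix $M>0$ and $\alpha\in(0,\frac16]$. There are $K,\varepsilon_0>0$ such that, if $[w_0]_0\le M$ and $E:=\|w_0\|_{C^m}\le\varepsilon_0$, then the solution is global and
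\[
\|u(\cdot+X(t),t)-\ub\|_{C^m}+|\dot X(t)|\le \frac{KE^{2\alpha}}{(1+t)^{\frac12-\alpha}},\qquad |X(t)|\le K(1+t)^{2\alpha}.
\]
\end{corollary}

\begin{proof}
Take $\beta=4\alpha/(1+2\alpha)$, so that $\gamma=\frac12-\alpha$. Interpolating between $|\int_Iw_0|\le M$ and $|\int_Iw_0|\le E|I|$ gives $[w_0]_\beta\le M^{1-\beta}E^\beta$. Thus $E_0\le C_ME$. Now use $1+E_0^2t\ge E_0^2(1+t)$ and $|X_*|\le CM$.
\end{proof}

\begin{corollary}\label{corNS}
The conclusions of Theorem~\ref{main} and Corollary~\ref{cor} hold for every viscous shock of~\eqref{NS}, whatever its amplitude.
\end{corollary}

This follows from Proposition~\ref{pNS} below.

\begin{remark}
Corollary~\ref{cor} admits finite sums of mean-zero periodic functions with unrelated periods, derivatives of bounded slowly varying functions, and integrable perturbations of large $L^1$-norm. By H\"older's inequality, Theorem~\ref{main} also admits perturbations that are small in $L^p\cap C^m$, $1<p\le2$, and gives the rate $t^{-1/(p+1)}$. Sums of all these are admissible.
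\end{remark}

\begin{remark}
The shift cannot be dispensed with. Since $\ell\ne0$, some incoming mode $(k,+)$ has $\ell r_k^+\ne0$. If $w_0$ vanishes for $x\le0$ and is a small nonzero multiple of $x^{\beta-1}r_k^+$ for $x\ge1$, then $|X(t)|$ grows exactly like $t^\beta$ by~\eqref{est2}. The solution then stays close to no fixed translate of $\ub$.
\end{remark}

\begin{remark}
We have not tried to minimize $m$. In case (P) with constant $B$, one may replace $\|w_0\|_{C^m}$ by $\|w_0\|_\infty$ and start at $t=1$, by parabolic smoothing. The heat-conducting Navier--Stokes system violates (H4) and is not covered; see~\S\ref{sOut}.
\end{remark}

\subsection{Strategy of proof}

We assume that the perturbation is bounded by a function $\delta(t)\sim t^{-\gamma}$ up to time $T$ and improve this bound at time $T$. Fix a small $\theta>0$.

On $[0,\theta T]$ we follow only the primitive of the perturbation. It is transported along straight characteristics and reflected at the shock by an exact linear relation. The nonlinearity is a source of size $\delta(t)^2$. Because $\gamma<\frac12$, its total effect carries the small factor $\theta^{1-2\gamma}$. This is where giving up some decay, as in~\cite{AdR}, pays off.

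On $[\theta T,T]$ and away from the shock, each mode solves a viscous Burgers equation up to an error $O(\delta^4)$. The Cole--Hopf formula turns the bound on the primitive into a bound on the amplitude. Near the shock, the linear estimates of~\cite{ZH,MZ3} show that the solution is controlled by the incoming modes. We therefore bound the incoming modes first, then the neighborhood of the shock, and the outgoing modes last.

Combining the transport of averages with genuinely nonlinear decay goes back to the inviscid theory of Glimm and Lax~\cite{GL}; see also~\cite{BCM}. The reduction to Burgers equations is a form of weakly nonlinear geometric optics~\cite{DM}. Regularity is controlled by a damping estimate in the spirit of~\cite{MZ4}, of which nonlocalized versions appear in~\cite{AdR,Ba}.

\subsection{Outline}

Section~\ref{sHeur} explains the exponents by means of the Burgers equation. Sections~\ref{sPre} and~\ref{sLin} contain preliminaries and the linear theory. The tools for the iteration are developed in~\S\ref{sIt} and combined in~\S\ref{sProof}. Open questions are collected in~\S\ref{sOut}. Two regularity lemmas are proved in the appendices.

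\paragraph*{Notation.} Constants $C,\eta>0$, and those implicit in $\lesssim$ and $O(\cdot)$, depend only on the system, the shock and $\beta$, unless we say otherwise. They may change from line to line.

\section{Heuristic behind the decay rate}\label{sHeur}

We begin with a rigorous estimate for the model problem, which is also used later.

\begin{lemma}\label{CH}
Let $g$ be bounded and continuous, with $|\int_Ig|\le P+\kappa|I|$ for all intervals $I$. The bounded solution of $z_t+zz_y=\nu z_{yy}$, $z(0)=g$, satisfies
\[
\|z(\tau)\|_\infty^2\le16\Big(\kappa^2+\frac{P+\nu}{\tau}\Big),\qquad \tau>0.
\]
\end{lemma}

\begin{proof}
By the Cole--Hopf formula, $z(y,\tau)=\tau^{-1}\int s\,d\pi(s)$, where the probability measure $\pi$ has density proportional to
\[
\exp\Big(-\frac1{2\nu}\Big(\frac{s^2}{2\tau}+\int_y^{y-s}g\Big)\Big).
\]
With $H=P+\kappa^2\tau$ we have $|\int_y^{y-s}g|\le H+s^2/(4\tau)$. Hence
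\[
\int e^{s^2/(16\nu\tau)}d\pi\le e^{H/\nu}\,\frac{\int e^{-s^2/(16\nu\tau)}ds}{\int e^{-3s^2/(8\nu\tau)}ds}=\sqrt6\,e^{H/\nu}.
\]
Jensen's inequality gives $\int s^2d\pi\le16\tau(H+\nu)$, and the claim follows.
\end{proof}

The rest of this section is motivation only. If $|\int_Ig|\le|I|^\beta$, one may take $P=h^\beta$ and $\kappa=h^{\beta-1}$ for any $h>0$. The choice $h=\tau^{1/(2-\beta)}$ produces the rate $\tau^{-\gamma}$. A hump of width $h$ and mass $h^\beta$ keeps its height until time $h^{2-\beta}$, so we expect this rate to be optimal.

For a system, two errors enter. Quadratic interactions before time $\theta T$ change $P$ by $\int_0^{\theta T}\delta(t)^2dt$. This must be small compared with $T\delta(T)^2$, which can be arranged if $\gamma<\frac12$ but not if $\gamma=\frac12$. The error in the Burgers approximation accumulates to $T\delta(T)^4$. This must be small compared with $\delta(T)$, which requires $\gamma\ge\frac13$. These two conditions give the range $0<\beta\le\frac12$.

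\section{Preliminaries}\label{sPre}

By (H2) and (H3), the end states are hyperbolic equilibria of the profile equation~\cite{MP,MZ3}. So $\ub-u_\pm$ and all its derivatives are $O(e^{-\eta|x|})$ for $\pm x\ge0$. Expanding the eigenvalues in (H3) at $\xi=0$ shows that $\nu_i^\pm:=l_i^\pm B_\pm r_i^\pm>0$. Let $L_\pm=B_\pm\partial_x^2-A_\pm\partial_x$.

\begin{proposition}\label{pConst}
For $k=0,1,2$ and $t\ge0$ we have $\|\partial_x^ke^{tL_\pm}g\|_\infty\lesssim(1+t)^{-k/2}\|g\|_{C^{k+2}}$.
\end{proposition}

\begin{proof}
Recall that the kernel of a Fourier multiplier $h$ has $L^1$-norm at most $C\|h\|_{L^2}^{1/2}\|h'\|_{L^2}^{1/2}$. Near $\xi=0$ the symbol of $e^{tL_\pm}$ is $\sum_ie^{t\lambda_i(\xi)}P_i(\xi)$, with smooth projections $P_i$ and $\lambda_i=-\mathrm ia_i\xi-\nu_i\xi^2+O(\xi^3)$. After removing the translation $e^{-\mathrm ia_i\xi t}$ from each summand, the inequality gives the factor $(1+t)^{-k/2}$. Away from $\xi=0$, the symbol is $O(e^{-\eta t})$ in both cases of (H1), and its derivative is $O(t|\xi|e^{-\eta t})$. We divide it by $1+\xi^2$ and use the same inequality.
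\end{proof}

\begin{proposition}\label{pNS}
Every viscous shock of~\eqref{NS} satisfies (H1)--(H4) and (D1)--(D3).
\end{proposition}

\begin{proof}
The profile obeys $\bar U'=-\sigma\vb'$ and
\[
-\mu\sigma\vb'/\vb=\sigma^2(\vb-v_-)+p(\vb)-p(v_-).
\]
Here $\sigma\ne0$ since $p'<0$, and by reflection we may assume $\sigma>0$. Strict convexity of $p$ gives $\vb'>0$ and $c_+<\sigma<c_-$, where $c_\pm=\sqrt{-p'(v_\pm)}$. The characteristic speeds are $-\sigma-c_\pm$ and $-\sigma+c_\pm$, which gives (H2). Up to the shift $\mathrm i\sigma\xi$, the eigenvalues in (H3) solve $\lambda^2+\mu\xi^2\lambda/v_\pm+c_\pm^2\xi^2=0$, which gives (H3). Hypothesis (H4) follows from $p''>0$, and (D2) holds because the profile equation is scalar. The outgoing vector $(1,c_-)$ is not parallel to $u_+-u_-=(v_+-v_-)(1,-\sigma)$, so (D3) holds.

For (D1) we use the effective velocity, following Vasseur and Yao~\cite{VY}. An eigenfunction $(\phi,\psi)$ with $\lambda\neq0$, $\operatorname{Re}\lambda\ge0$ decays exponentially by (H3) and has mean zero. The functions $\Phi=\int_{-\infty}^x\phi$ and $\Psi=\int_{-\infty}^x\psi-\mu\phi/\vb$ solve
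\[
(\lambda-\sigma\partial_x)\Phi-\Psi'=\mu(\Phi'/\vb)',\qquad(\lambda-\sigma\partial_x)\Psi+p'(\vb)\Phi'=0 .
\]
Let $k=-1/p'(\vb)$, so that $k>0$ and $k'>0$. Testing with $\Phi$ and $k\Psi$ yields
\[
\operatorname{Re}\lambda\int\big(|\Phi|^2+k|\Psi|^2\big)+\frac\sigma2\int k'|\Psi|^2+\mu\int\frac{|\Phi'|^2}{\vb}=0 .
\]
Hence $\Phi=\Psi=0$.
\end{proof}

\section{Semigroup decomposition and linear estimates}\label{sLin}

The Green's function of $\partial_t-L$ has exponentially decaying tails, so $e^{tL}$ acts on bounded functions and Duhamel's formula holds for bounded classical solutions. For $\pm y\ge0$, let $Z(y,t)$ be the finite set consisting of
\begin{itemize}
\item the points $y+a_k^\pm t$, $k=1,\dots,n$;
\item the points $a\,(t-|y/a_k^\pm|)$, where $(k,\pm)$ is incoming, $|y|\le|a_k^\pm|t$, and $a$ is the speed of an outgoing mode on either side.
\end{itemize}
We use the following weakened form of the pointwise bounds for Lax shocks. The exponentially decaying parts of the Green's function, including its singular part in case (NS), are collected in the first term on the right.

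\begin{proposition}[\cite{ZH,Z} for (P), \cite{MZ3} for (NS)]\label{pG}
Assume (H1)--(H3) and (D1)--(D3). Then $\|e^{tL}g\|_\infty\lesssim\|g\|_\infty$ for $0\le t\le1$. For $t\ge1$, $k\in\{0,1\}$ and $g\in C^k$ there is a scalar $b$ such that, for all $x\in\R$,
\[
\big|(e^{tL}\partial_x^kg)(x)-b\,\ub'(x)\big|\lesssim e^{-\eta t}\|g\|_{C^k}+t^{-\frac{1+k}2}\int_\R\sum_{z\in Z(y,t)}e^{-\frac{(x-z)^2}{Ct}}|g(y)|\,dy .
\]
\end{proposition}

Fix a smooth $\varphi$ supported in $[-1,1]$ with $\langle\varphi,\ub'\rangle_{L^2}=1$; translating $\ub$ changes nothing essential, and $\ub'$ vanishes nowhere. Put
\[
\Pi g=g-\langle\varphi,g\rangle\ub',\qquad S(t)=\Pi e^{tL}.
\]
Since $\Pi\ub'=0$, Proposition~\ref{pG} gives
\begin{equation}\label{L1}
\|S(t)\partial_x^kg\|_\infty\lesssim(1+t)^{-k/2}\|g\|_{C^k},\qquad k=0,1,\quad t\ge0 .
\end{equation}
All speeds are nonzero. So we can fix $\rho\in(0,1)$ such that $|z|\ge2\rho t$ for all $z\in Z(y,t)$ whenever $|y|\le2\rho t$. It follows that
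\begin{equation}\label{L2}
\sup_{|x|\le\rho t}|S(t)g|\lesssim e^{-\eta t}\|g\|_\infty\qquad\text{if }\operatorname{supp}g\subset[-2\rho t,2\rho t]\text{ and }\rho t\ge1 .
\end{equation}

\subsection{Estimates near the shock}

After a long time, the solution near the shock remembers only the incoming part of the data. To quantify this, define
\[
\In_D(g)=\max_{(k,\pm)\text{ incoming}}\ \sup_{\pm x\ge D}|l_k^\pm g(x)| .
\]

\begin{lemma}\label{lMem}
For $D=\rho\tau\ge2$ and $g\in C^3$ we have
\[
\sup_{|x|\le D}|S(\tau)g|\lesssim\In_D(g)+\tau^{-1/3}\|g\|_{C^3}.
\]
\end{lemma}

\begin{proof}
Let $\chi_\pm$ be smooth cut-offs that equal $1$ for $\pm x\ge2D$ and $0$ for $\pm x\le D$. Write
\[
g=(1-\chi_+-\chi_-)g+\sum_{i,\pm}\chi_\pm(l_i^\pm g)\,r_i^\pm .
\]
The first term is handled by~\eqref{L2}, and the incoming terms by~\eqref{L1}. Consider an outgoing mode, say $(j,-)$. We drop the sign and normalize $\|g\|_{C^3}=1$.

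Let $h$ solve $h_t+a_jh_x=\nu_jh_{xx}$ with $h(0)=\chi_-l_jg$. Since $l_j(B_--\nu_j)r_j=0$, there is a vector $s$ with $(A_--a_j)s=(B_--\nu_j)r_j$. Then $\zeta=r_jh+sh_x$ satisfies
\[
(\partial_t-L_-)\zeta=(\nu_j-B_-)s\,h_{xxx}.
\]
We have $\|h_{xx}(t)\|_{C^1}\lesssim(1+t)^{-1}$. Because $a_j<0$ and $h(0)$ is supported in $x\le-D$, the heat kernel shows that $h$ and its first three derivatives are $O(e^{-\eta D})$ on $\{x\ge-D/2,\ t\ge0\}$, and also on $\{x\ge-D,\ t=\tau\}$. The operator $L-L_-$ is in divergence form, and its coefficients are $O(e^{-\eta D})$ on $x\le-D/2$. Hence
\[
(\partial_t-L)\zeta=\partial_xF,\qquad \|F(t)\|_{C^1}\lesssim(1+t)^{-1}+e^{-\eta D}.
\]
By Duhamel's formula,
\[
S(\tau)\big(r_jh(0)\big)=\Pi\zeta(\tau)-S(\tau)\partial_x\big(sh(0)\big)-\int_0^\tau S(\tau-t)\partial_xF(t)\,dt .
\]
On $|x|\le D$ the first term is exponentially small. The other two are $O(\tau^{-1/2}\log\tau)$ by~\eqref{L1}.
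\end{proof}

\section{Nonlinear iteration scheme}\label{sIt}

\subsection{Perturbation equation and choice of shift}

We write
\[
u(x+X(t),t)=\ub(x)+w(x,t),\qquad\langle\varphi,w(t)\rangle=0 .
\]
The implicit function theorem determines $X\in C^1$ as long as $w$ is small. Initially $|X(0)|\lesssim E_0$, and therefore
\begin{equation}\label{init}
\|w(0)\|_{C^m}\lesssim E_0,\qquad\Big|\int_I\big(w(0)-w_0\big)dx\Big|\lesssim E_0\quad\text{for all }I .
\end{equation}
The perturbation solves
\begin{equation}\label{pert}
w_t=J_x+\dot X\ub',\qquad J=B(\ub+w)(\ub+w)_x-B(\ub)\ub'-f(\ub+w)+f(\ub)+\dot Xw .
\end{equation}
Pairing with $\varphi$ gives $|\dot X|\lesssim\|w\|_{C^1}$. Thus $J_x=Lw+N_x$ with $\|N\|_{C^{m-1}}\lesssim\|w\|_{C^m}^2$. We apply $\Pi$ to Duhamel's formula and use $L\ub'=0$, $\Pi w=w$ and~\eqref{L1}. This gives
\begin{equation}\label{Duh}
\|w(t)-S(\tau)w(t-\tau)\|_\infty\lesssim\sqrt\tau\sup_{t-\tau\le s\le t}\|w(s)\|_{C^m}^2,\qquad0\le\tau\le t .
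\end{equation}

\subsection{Regularity control}

The following lemma reduces the problem to an estimate in $L^\infty$. It is proved in Appendix~\ref{aB}.

\begin{lemma}\label{lDamp}
There are $\kappa_0,\delta_*\in(0,1)$ with the following property. Let $\delta\colon[0,\infty)\to(0,\delta_*]$ satisfy $-\delta_*\delta\le\delta'\le0$, and let $\|w(0)\|_{C^m}\le\kappa_0\delta(0)$. Suppose that, for some $T\ge0$,
\[
\|w(t)\|_{C^m}\le\delta(t)\quad\text{and}\quad\|w(t)\|_\infty\le\kappa_0\delta(t)\qquad\text{on }[0,T].
\]
Then the solution extends to $[0,T+1]$ and satisfies $\|w(t)\|_{C^m}\le\delta(t)$ there.
\end{lemma}

\begin{corollary}\label{cShort}
There are $C_*,c_*>0$ such that, for small $E_0>0$, the solution exists on $[0,c_*E_0^{-2}]$ and satisfies $\|w(t)\|_{C^m}\le C_*E_0$ there.
\end{corollary}

\begin{proof}
While this bound holds, \eqref{L1}, \eqref{init} and~\eqref{Duh} give $\|w(t)\|_\infty\le CE_0+C\sqrt{c_*}\,C_*^2E_0$. This is at most $\kappa_0C_*E_0$ if $C_*$ is large and then $c_*$ is small. Apply Lemma~\ref{lDamp} repeatedly with $\delta\equiv C_*E_0$.
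\end{proof}

Away from the shock, derivatives of $w$ are smaller than $w$ itself. The next lemma is proved in Appendix~\ref{aA}.

\begin{lemma}\label{lInt}
Let $0<\delta\le\delta_*$ and $1\le R\le\min\{t,\delta^{-2}\}$. If $\|w\|_{C^m}\le\delta$ on $[t-R,t]$, then
\[
|\partial_x^kw(x,t)|\lesssim\delta R^{-k/2}\qquad\text{for }|x|\ge R,\quad k=1,2,3 .
\]
\end{lemma}

\subsection{Transport of mass}

Define primitives $W^\pm$ on the half-lines $\pm x\ge0$ by
\[
W^\pm(x,0)=\int_0^xw(y,0)\,dy,\qquad W_t^\pm=J+\dot X(\ub-u_\pm).
\]
By~\eqref{pert}, $W_x^\pm=w$. At $x=0$ they are linked by the exact relation
\begin{equation}\label{RH}
W^-(0,t)-W^+(0,t)=(X(t)-X(0))(u_+-u_-).
\end{equation}
We write $W_i^\pm=l_i^\pm W^\pm$.

\begin{proposition}\label{pMass}
Let $E_0\le\delta_0\le\delta_*$, and put
\[
\delta(t)=\delta_0(1+\delta_0^2t)^{-\gamma},\qquad P(t)=(1+\delta_0^2t)^{1-2\gamma}.
\]
If $\|w\|_{C^m}\le\delta(\cdot)$ on $[0,t]$, then $|X(t)-X_*(t)|\lesssim P(t)$, and for all intervals $I$
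\[
\Big|\int_Iw(x,t)\,dx\Big|\lesssim(E_0|I|)^\beta+P(t).
\]
\end{proposition}

\begin{proof}
For $s\le t$ we apply Lemma~\ref{lInt} with $\delta(s/2)\le2\delta(s)$ and $R=\min\{|x|,s/2,\delta(s/2)^{-2}\}$. If $R<1$ we use $|w_x|\le\delta(s)$ instead. Since
\[
W_t^\pm+A_\pm W_x^\pm=O\big(|w_x|+\delta^2+\delta e^{-\eta|x|}\big),
\]
we obtain
\[
\big|(\partial_s+a_i^\pm\partial_x)W_i^\pm(x,s)\big|\lesssim\delta(s)^2+\delta(s)\big(|x|^{-1/2}+s^{-1/2}\big).
\]
Along a characteristic we have $|x|=|a_i^\pm||s-s_0|$ for some $s_0\in\R$. Moreover $\delta(s)\le\delta_0^{1-2\gamma}s^{-\gamma}$ and $\gamma<\frac12$. Hence
\[
\int_0^t\delta(s)^2ds\lesssim P(t),\qquad\sup_{s_0}\int_0^t\frac{\delta(s)}{|s-s_0|^{1/2}}\,ds\lesssim(\delta_0^2t)^{\frac12-\gamma}\le P(t).
\]
So $W_i^\pm$ varies by $O(P(t))$ along each of its characteristics up to time $t$.

If $(i,\pm)$ is incoming, or if it is outgoing and $|x|\ge|a_i^\pm|t$, it follows that
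\begin{equation}\label{char1}
W_i^\pm(x,t)=W_i^\pm(x-a_i^\pm t,0)+O(P(t)).
\end{equation}
By (D3), relation~\eqref{RH} expresses $X(s)-X(0)$ and the outgoing values $W_j^\pm(0,s)$ as fixed linear combinations of the incoming ones. Applying $\ell$ to~\eqref{RH} and using~\eqref{char1} and~\eqref{init} gives the bound on $X-X_*$. For an outgoing mode with speed $a$, and $|x|\le|a|t$, we follow the characteristic back to the shock and find constants $c_k^\pm$ such that its primitive equals
\begin{equation}\label{char2}
\sum_{(k,\pm)\text{ incoming}}c_k^\pm\,W_k^\pm\big(-a_k^\pm(t-x/a),0\big)+O(P(t)).
\end{equation}
By~\eqref{init}, the main terms in~\eqref{char1} and~\eqref{char2} vary by at most $C(E_0|I|)^\beta+CE_0$ over an interval $I$. Splitting $I$ at $0$ and at the points $a_j^\pm t$ completes the proof.
\end{proof}

\subsection{Derivation of the viscous Burgers equation}

We work to the left of the shock and drop the sign $-$. The right side is obtained by reflection.

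\begin{proposition}\label{pNF}
Fix $K\ge1$ and a mode $i$. Let $\delta>0$ be small, depending on $K$, and let $R\ge\delta^{-2}/K$. Suppose that on $\{x\le-R\}\times[t_1,t_2]$
\[
|\dot X|\le K\delta,\qquad|\partial_x^kw|\le K\delta^{k+1},\quad k=0,1,2,3 .
\]
Then there are a coordinate $y(x,t)$ and a function $z$ on this set with
\[
y_x=1+O(\delta),\qquad y_t=O(\delta),\qquad z=l_iw+O(\delta^2),\qquad z_y=O(\delta^2),
\]
such that, in the variables $(y,t)$,
\[
z_t+(a_i+q^i_{ii}z)z_y-\nu_iz_{yy}=O(\delta^4).
\]
The implied constants depend on $K$.
\end{proposition}

\begin{proof}
Put $w_j=l_jw$, $b_{ij}=l_iB_-r_j$ and $\D=\partial_t-\dot X\partial_x$. Since $e^{-\eta R}=O(\delta^4)$, Taylor expansion of~\eqref{pert} gives
\[
\D w_i+a_i\partial_xw_i+\sum_{j,k}q^i_{jk}w_j\partial_xw_k-\sum_jb_{ij}\partial_x^2w_j=O(\delta^4).
\]
In the same way,
\[
(\D+a_j\partial_x)W_j=O(\delta^2),\qquad(\D+a_j\partial_x)w_j=O(\delta^3),\qquad(\D+a_j\partial_x)\partial_xw_j=O(\delta^4).
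\]
For $j\ne i$, the operator $(a_i-a_j)^{-1}(\D+a_i\partial_x)$ therefore maps $\frac12w_j^2$, $w_iw_j$ and $\partial_xw_j$ to $w_j\partial_xw_j$, $w_i\partial_xw_j$ and $\partial_x^2w_j$, respectively, up to $O(\delta^4)$. Define
\[
z=w_i+\sum_{j\ne i}\frac{\frac12q^i_{jj}w_j^2+q^i_{ij}w_iw_j-b_{ij}\partial_xw_j}{a_i-a_j}.
\]
Then $\partial_x^k(z-w_i)=O(\delta^{k+2})$ for $k\le2$. By (H4) there are no terms with three distinct indices, so
\[
\D z+\lambda z_x-\nu_iz_{xx}=O(\delta^4),\qquad\lambda=a_i+q^i_{ii}z+\sum_{j\ne i}q^i_{ij}w_j .
\]
The remaining coupling in $\lambda$ is removed by the coordinate
\[
y=x+X(t)-\sum_{j\ne i}\frac{q^i_{ij}}{a_i-a_j}\,W_j .
\]
Indeed, $y_x=1+O(\delta)$, $y_t=O(\delta)$, $y_{xx}=O(\delta^2)$ and
\[
(\D+\lambda\partial_x)y=a_i+q^i_{ii}z+O(\delta^2).
\]
Since $z_y=O(\delta^2)$ and $z_{yy}=O(\delta^3)$, the chain rule gives the claim.
\end{proof}

\subsection{Application of the Cole--Hopf transform}

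We now extend Lemma~\ref{CH} to a forced equation on a half-line.

\begin{lemma}\label{lComp}
Fix $a,q\ne0$ and $\nu>0$. There are $C,\lambda,\eta_0>0$ with the following property. Let $z$ be a classical solution of
\[
z_t+(a+qz)z_y-\nu z_{yy}=F\qquad\text{on }\{0\le t\le\tau,\ y\le b(t)\},
\]
where $|b'|\le\eta_0$, $|z|+|z_y|\le\Delta\le\eta_0$, $|F|\le F_0$ and $\tau F_0\le\eta_0$. Suppose that $|\int_Iz(y,0)\,dy|\le P+\kappa|I|$ for all $I\subset(-\infty,b(0)]$, and put
\[
Q=C\Big(\kappa+\sqrt{(1+P)/\tau}\Big)+\tau F_0 .
\]
\begin{itemize}
\item[(i)] If $a>0$, then $|z(y,\tau)|\le Q+2\Delta e^{-\lambda(b(\tau)-y)}$.
\item[(ii)] If $a<0$, $D\ge1$, and $|z|\le z_*$ on the strip $b(t)-D\le y\le b(t)$, then $|z(y,\tau)|\le Q+z_*+\Delta e^{-\lambda(D-1)}$.
\end{itemize}
\end{lemma}

\begin{proof}
Replacing $(z,q)$ by $(-z,-q)$, we see that upper bounds suffice. Put $\lambda=|a|/(4\nu)$.

In case (i), let $g$ be a continuous extension of $z(\cdot,0)$ with $|g|\le\Delta$ that vanishes for $y\ge b(0)+1$, and put $e_0=0$. In case (ii), let $g=\chi z(\cdot,0)$, where $\chi$ decreases from $1$ to $0$ on $[b(0)-D,b(0)-D+1]$. There we may assume $z_*\le\Delta$, and we put $e_0=z_*+\Delta e^{-\lambda(D-1)}$. In both cases $|\int_Ig|\le P+1+\kappa|I|$ for all $I\subset\R$.

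Let $e(t)=e_0+F_0t$, and let $\hat z$ solve
\[
\hat z_t+\omega\hat z_y=\nu\hat z_{yy}\quad\text{on }\R,\qquad\omega=a+qe(t)+q\hat z,\qquad\hat z(0)=g .
\]
Up to a time-dependent translation, $q\hat z$ solves the Burgers equation. Hence $|\hat z|\le\Delta$, and Lemma~\ref{CH} gives $|\hat z(\tau)|\le Q-\tau F_0$. The difference $d=z-\hat z-e$ is bounded and satisfies
\[
d_t+\omega d_y-\nu d_{yy}+qz_y\,d=F-F_0\le0 .
\]
Note that $\omega=a+O(\eta_0)$ and $qz_y=O(\eta_0)$.

In case (i), we have $d\le0$ at $t=0$ and $d\le2\Delta$ at $y=b(t)$. For small $\eta_0$, the function $2\Delta e^{\lambda(y-b(t))}$ is a supersolution, because $\lambda(\omega-b')-\nu\lambda^2+qz_y\ge0$. The maximum principle gives (i).

In case (ii), the function $\Delta e^{-\lambda(y-b(t)+D-1)}$ is a supersolution of $\partial_t+\omega\partial_y-\nu\partial_y^2$ on $\R$, and it dominates $|g|$ at $t=0$. Hence $|\hat z(b(t),t)|\le\Delta e^{-\lambda(D-1)}$. By the choice of $e_0$, we have $d\le0$ on the whole parabolic boundary. Thus $d\le0$ everywhere, which gives (ii).
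\end{proof}

\section{Nonlinear stability argument}\label{sProof}

\begin{proof}[Proof of Theorem~\ref{main}]
The case $E_0=0$ is trivial.

\paragraph*{Template function.} Let $\varepsilon>0$ be small and $0<E_0\le\varepsilon^2$. Set
\[
\delta_0=E_0/\varepsilon\le\varepsilon,\qquad\delta(t)=\delta_0(1+\delta_0^2t)^{-\gamma}.
\]
We call $T\ge0$ \emph{admissible} if the solution exists on $[0,T]$ and $\|w(t)\|_{C^m}\le\delta(t)$ there.

\paragraph*{Approach.} We show that, for sufficiently small $\varepsilon$,
\begin{equation}\label{key}
\|w(T)\|_\infty\le\kappa_0\,\delta(T)\qquad\text{for all admissible }T .
\end{equation}
By~\eqref{init}, $T=0$ is admissible and $\|w(0)\|_{C^m}\le\kappa_0\delta_0$. So~\eqref{key} and Lemma~\ref{lDamp} imply that every $T$ is admissible. This gives~\eqref{est1}, and~\eqref{est2} follows from Proposition~\ref{pMass} since $1-2\gamma=\beta/(2-\beta)$. Uniqueness is part of the local theory.

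We use two auxiliary parameters $\theta,c\in(0,\frac12)$. A quantity is $o(1)$ if it tends to zero as $\varepsilon\to0$ for fixed $\theta$ and $c$, uniformly in the data and in admissible $T$. Constants depend on $\theta$ or $c$ only where a subscript says so.

\paragraph*{Short-time bound.} For $T\le c_*E_0^{-2}$, Corollary~\ref{cShort} gives
\begin{equation}\label{short}
\|w(T)\|_\infty\le C_*\varepsilon\,(1+c_*\varepsilon^{-2})^\gamma\,\delta(T)=o(1)\,\delta(T),
\end{equation}
because $\gamma<\frac12$.

\paragraph*{Scales for large times.} Let $T\ge c_*E_0^{-2}$ be admissible, so that $\delta_0^2T\ge c_*\varepsilon^{-2}$. Write
\[
\delta=\delta(T),\qquad\Lambda=\delta^2T,\qquad R=\tfrac12c\,\delta^{-2}.
\]
Then $\Lambda$ is comparable to $(\delta_0^2T)^{1-2\gamma}$. Since $\frac13\le\gamma<\frac12$,
\begin{equation}\label{scales}
\Lambda^{-1}=o(1),\qquad\delta^3T\le\delta_0\,(\delta_0^2T)^{1-3\gamma}=o(1).
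\end{equation}
On $[\theta T/2,T]$ we have $\delta(t)\le C_\theta\delta$, and $R/T=o(1)$. Apply Lemma~\ref{lInt} with $C_\theta\delta$ and $\min\{R,(C_\theta\delta)^{-2}\}$ in place of $\delta$ and $R$. It gives
\[
|\partial_x^kw|\le C_{\theta,c}\,\delta^{k+1}\qquad\text{on }\{|x|\ge R\}\times[\theta T,T],\quad k\le3 .
\]
So Proposition~\ref{pNF} applies to every mode on this set. Each resulting function $z$ solves a Burgers equation with a forcing bounded by $F_0=C_{\theta,c}\delta^4$. By~\eqref{scales}, $TF_0=o(1)\delta$.

\paragraph*{Bound on the mass at time $\theta T$.} The identity $\beta(1-\gamma)=1-2\gamma$ shows that $(\delta_0\delta T)^\beta\lesssim\Lambda$. Therefore
\[
(E_0|I|)^\beta\le\varepsilon^\beta(\delta_0\delta T)^\beta\Big(1+\frac{|I|}{\delta T}\Big)\lesssim\varepsilon^\beta\big(\Lambda+\delta|I|\big).
\]
Also $P(\theta T)\lesssim1+\theta^{1-2\gamma}\Lambda$. We have $z\,y_x=l_i^\pm w+O_{\theta,c}(\delta^2)$ and $\frac12\le y_x\le2$. So Proposition~\ref{pMass} yields
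\[
\Big|\int_Iz(y,\theta T)\,dy\Big|\le\big(C\theta^{1-2\gamma}+o(1)\big)\Lambda+o(1)\,\delta\,|I|
\]
for all intervals $I$ in the domain of $z$. Hence Lemma~\ref{lComp} applies on $[\theta T,T]$, with $b(t)$ the image of the line $|x|=R$, with $\Delta=C_{\theta,c}\delta$, and with
\begin{equation}\label{Q}
Q\le\big(C\theta^{\frac12-\gamma}+o(1)\big)\,\delta .
\end{equation}

\paragraph*{Bound on the incoming modes.} Points with $|x|\ge2R$ have distance at least $R/2$ from $b(T)$ in the coordinate $y$. By Lemma~\ref{lComp}(i) and~\eqref{Q},
\[
\In_{2R}(w(T))\le\big(C\theta^{\frac12-\gamma}+o(1)\big)\,\delta .
\]
The left side does not depend on $\theta$, and $\theta$ is arbitrary. Together with~\eqref{short}, this proves that for every fixed $c$
\begin{equation}\label{inc}
\In_{c\,\delta(t)^{-2}}(w(t))=o(1)\,\delta(t)\qquad\text{for all admissible }t .
\end{equation}

\paragraph*{Bound near the shock.} Let $t\in[\theta T,T]$ and $\tau=2R/\rho$. For small $\varepsilon$ we have $t-\tau\ge\theta T/2$. Since $c\,\delta(t-\tau)^{-2}\le2R$, estimate~\eqref{inc} gives $\In_{2R}(w(t-\tau))=o(1)\delta$. By~\eqref{Duh} and Lemma~\ref{lMem},
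\begin{equation}\label{core}
\sup_{|x|\le2R}|w(x,t)|\le o(1)\delta+C_\theta\tau^{-1/3}\delta+C_\theta\sqrt\tau\,\delta^2\le\big(C_\theta\sqrt c+o(1)\big)\,\delta .
\end{equation}

\paragraph*{Bound on the outgoing modes.} We apply Lemma~\ref{lComp}(ii) with $D=R/2$. The strip in that lemma lies in $\{R\le|x|\le2R\}$. By~\eqref{core} we may thus take $z_*=(C_\theta\sqrt c+o(1))\delta$. With~\eqref{Q}, every outgoing mode satisfies
\begin{equation}\label{out}
\sup_{\pm x\ge R}|l_j^\pm w(x,T)|\le\big(C\theta^{\frac12-\gamma}+C_\theta\sqrt c+o(1)\big)\,\delta .
\end{equation}

\paragraph*{Proof of the key estimate.} By~\eqref{short}, \eqref{inc}, \eqref{core} and~\eqref{out}, all admissible $T$ satisfy
\[
\|w(T)\|_\infty\le\big(C\theta^{\frac12-\gamma}+C_\theta\sqrt c+o(1)\big)\,\delta(T).
\]
We choose first $\theta$, then $c$, and finally $\varepsilon$ so small that each of the three terms is at most $\kappa_0/3$. This proves~\eqref{key}, and the theorem holds with $\varepsilon_0=\varepsilon^2$.
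\end{proof}

\section{Discussion and outlook}\label{sOut}

\subsection{Resonant and linearly degenerate systems}

If $q^i_{jk}\ne0$ for distinct indices, the term $w_j\partial_xw_k$ cannot be removed in Proposition~\ref{pNF}. It is as large as the Burgers nonlinearity and couples the modes resonantly~\cite{MR}. Such interactions can amplify small oscillations in inviscid systems~\cite{JMR}, so we do not expect Corollary~\ref{cor} to hold for all systems. The heat-conducting Navier--Stokes equations have both a resonant triad and a linearly degenerate field, and their shocks remain open in the present class of perturbations.

\subsection{Faster growth of the mass}

The restriction $\beta\le\frac12$ is used only in~\eqref{scales}, where the error $O(\delta^4)$ is estimated pointwise. This error should be concentrated in thin layers around weak shocks, which suggests that larger $\beta$ are admissible. Reaching $\beta=1$ would give a viscous counterpart of the Glimm--Lax theorem~\cite{GL} near a strong shock. At the other end, we do not know whether Corollary~\ref{cor} holds with $\alpha=0$.

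\appendix

\section{Regularity away from the shock}\label{aA}

\begin{proof}[Proof of Lemma~\ref{lInt}]
We treat $x\le-R$. For $s\in\frac12\mathbb N_0$ and $j\in\mathbb N_0$ define
\[
|g|_s=\|g(\sqrt R\,\cdot)\|_{C^s},\qquad\|g\|_{s,j}=\sum_{i\le j}|\partial_x^ig|_s .
\]
These are algebra norms, uniformly in $R$. By translation invariance, Proposition~\ref{pConst} gives $|\partial_x^ke^{\tau L_-}g|_s\lesssim(1+\tau)^{-k/2}\|g\|_{s,k+2}$ for $k\le2$. We combine this with the interpolation inequality
\[
|h|_{s+\frac12}\lesssim|h|_s+R^{1/4}|h|_s^{1/2}|\partial_xh|_s^{1/2}.
\]
For $0\le\tau\le R$ and $k=0,1$ we obtain
\begin{equation}\label{half}
\|e^{\tau L_-}\partial_x^kg\|_{s+\frac12,j}\lesssim R^{1/4}(1+\tau)^{-\frac14-\frac k2}\|g\|_{s,j+4}.
\end{equation}

On $x\le-R/2$, equation~\eqref{pert} reads $w_t=L_-w+\partial_xN_-+G$, where
\[
N_-=\dot Xw-\big(f(u_-+w)-f(u_-)-A_-w\big)+\big(B(u_-+w)-B_-\big)w_x ,
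\]
and $G$ is $O(\delta e^{-\eta R})$ in $C^{m-2}$ on this half-line. Choose smooth cut-offs $\chi_0,\dots,\chi_6$ on $\R\times[t-R,t]$ with values in $[0,1]$ and derivatives of order $k$ bounded by $C_kR^{-k}$, such that
\begin{itemize}
\item $\chi_0$ vanishes for $x\ge-R/2$ and near time $t-R$;
\item $\chi_l=1$ on a neighborhood of the support of $\chi_{l+1}$;
\item $\chi_6=1$ on $\{x\le-R\}$ at time $t$.
\end{itemize}
We claim that $\|\chi_lw\|_{l/2,\,36-6l}\lesssim\delta$ on $[t-R,t]$. For $l=0$ this is the hypothesis. Assume it for some $l\le5$, and write $\chi=\chi_{l+1}$ and $j=36-6l$. Then
\[
(\partial_t-L_-)(\chi w)=\partial_x(\chi N_-)+G_1,\qquad G_1=[\partial_t-L_-,\chi]w-\chi_xN_-+\chi G .
\]
In $N_-$ and in the commutator we may replace $w$ by $\chi_lw$. Hence
\[
\|\chi N_-\|_{l/2,j-2}\lesssim\delta^2,\qquad\|G_1\|_{l/2,j-2}\lesssim\delta/R+R^{l/4}\delta e^{-\eta R}\lesssim\delta/R .
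\]
Duhamel's formula and~\eqref{half} give
\[
\|\chi w\|_{\frac{l+1}2,j-6}\lesssim R^{1/4}\int_0^R\Big(\frac{\delta^2}{(1+\tau)^{3/4}}+\frac{\delta}{R\,(1+\tau)^{1/4}}\Big)d\tau\lesssim\delta^2\sqrt R+\delta\lesssim\delta .
\]
This proves the claim. For $l=6$ it says $|\chi_6w|_3\lesssim\delta$, which implies the lemma.
\end{proof}

\section{Local existence and damping}\label{aB}

We use the Schauder estimate for linear parabolic systems with smooth bounded coefficients~\cite{Ei,Lu}. Since $m$ is not an integer, a solution $\psi$ with right-hand side $F$ satisfies
\[
\|\psi(t)\|_{C^m}\lesssim\|\psi(t_0)\|_{C^m}+\sup_{[t_0,t]}\|F\|_{C^{m-2}}\qquad\text{for }0\le t-t_0\le1 .
\]
If $t-t_0=1$, the first norm on the right may be replaced by $\|\psi(t_0)\|_\infty$.

In case (P), this estimate and a contraction argument give local existence and uniqueness in $C^m$. In case (NS) we return to the frame of~\eqref{NS} and use Kanel's identity~\cite{Ka}
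\begin{equation}\label{Kan}
\big(\mu(\log v)_x-U\big)_t=p(v)_x .
\end{equation}
Given $v$, solve the parabolic equation for $U$ and define $\tilde v$ by $(\log\tilde v)_t=U_x/v$. Then~\eqref{Kan} holds with $\tilde v$ on the left. So the map $v\mapsto\tilde v$ loses no derivatives, and it is a contraction on short time intervals. In both cases we obtain a constant $C_1$ such that, if $\|w(T)\|_{C^m}$ is small, the solution extends uniquely to $[T,T+1]$ with
\begin{equation}\label{loc}
\|w(t)\|_{C^m}\le C_1\|w(T)\|_{C^m}.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lDamp}]
Put $\omega=\kappa_0^{1/m}+\delta_*$. By interpolation,
\[
|\dot X|+\|w\|_{C^{m-1}}+\|w\|_{C^m}^2\lesssim\omega\,\delta\qquad\text{on }[0,T].
\]
Moreover, $\delta(s)\le e^{\delta_*(t-s)}\delta(t)$ for $s\le t$. We claim that
\begin{equation}\label{damp}
\|w(T)\|_{C^m}\lesssim\omega\,\delta(T).
\end{equation}
The lemma then follows from~\eqref{loc} for small $\kappa_0$ and $\delta_*$.

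In case (P), the Schauder estimate for $w_t-Lw=N_x+\dot X\ub'$ on $[\max\{0,T-1\},T]$ gives~\eqref{damp}.

In case (NS) we work in the frame of~\eqref{NS} and evaluate the profile at $x-\sigma t-X(t)$. Put $\psi=U-\bar U$ and $\phi=\log(v/\vb)$. The function $\psi_t-(\mu\psi_x/\vb)_x$ consists of a multiple of $\dot X$, terms linear in $(\phi,\phi_x)$, and the derivative of terms at least quadratic in $(\phi,\psi_x)$. It is therefore $O(\omega\delta)$ in $C^{m-2}$, and the Schauder estimate gives $\|\psi(T)\|_{C^m}\lesssim\omega\delta(T)$.

By~\eqref{Kan}, the function $\zeta=\mu\phi_x-\psi$ satisfies
\[
\zeta_t=\big(p(v)-p(\vb)\big)_x+\dot X\big(\mu(\log\vb)'-\bar U\big)'=-k\zeta+F,
\]
where $k=-\vb p'(\vb)/\mu\ge k_0>0$ and $\|F\|_{C^{m-1}}\lesssim\omega\delta$. The $C^{m-1}$-norm of $\exp(-\int_s^Tk\,dt)$ is $O(e^{-k_0(T-s)/2})$. If $\delta_*\le k_0/4$, integration in time gives $\|\zeta(T)\|_{C^{m-1}}\lesssim\omega\delta(T)$. This bounds $\phi(T)$ in $C^m$ and proves~\eqref{damp}.
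\end{proof}

\end{document}
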